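# Ricci flow on manifolds with boundary from continuous initial metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ricci flow with prescribed boundary conformal class and mean curvature. We prove existence and geometric uniqueness for every continuous initial metric, with no compatibility condition on the mean curvature. The existence time is controlled by the $C^0$ geometry of the initial metric, the supremum of the prescribed mean curvature, and a $C^{\alpha}$ norm of the conformal class, for any $\alpha>1/2$. The underlying estimate fails for $\alpha<1/2$. We deduce a uniform existence time under lower bounds on Ricci curvature, mean curvature and injectivity radii. We also show that, in every dimension at least three, the flow continues as long as its Ricci curvature is bounded.

## 1. Introduction

Let $M$ be a connected manifold of dimension $d=n+1\ge3$ with nonempty boundary. It is compact except in Section 3. We consider
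$$\partial_tG=-2\operatorname{Ric}(G)\ \text{ on }M,\qquad [G^T]=[\gamma],\quad \mathcal H(G)=\eta\ \text{ on }\partial M.\tag{1}$$
Here $[G^T]$ is the conformal class of the induced metric, and $\mathcal H$ is the trace of the second fundamental form $\mathcal A$ for the outward normal. Let $\mathrm{Diff}_\partial$ be the group of diffeomorphisms fixing $\partial M$ pointwise.

### Previous results

The boundary conditions in (1) come from Anderson [A]. After work of Shen [Sh] and Pulemotov [P] on special boundaries, Gianniotis proved the following. To my knowledge these are the best general results for (1).

* **Existence** [G1, Theorem 1.2]. A flow exists for smooth $g_0,\gamma,\eta$ with $[g_0^T]=[\gamma(0)]$ and $\mathcal H(g_0)=\eta(0)$. Its existence time is controlled by two-sided Ricci bounds for $g_0$ and $g_0^T$, injectivity radii, the diameter, and bounds on the boundary data. The latter include $\gamma\in C^{1+\epsilon}$ and $\eta\in C^{\epsilon}$ with $\epsilon>1-\frac1{n+3}$.
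* **Uniqueness** [G1, Theorem 1.3]. Solutions that are $C^3$ up to $\partial M\times\{0\}$ are determined by their data. This regularity forces further compatibility conditions, so the theorem does not cover the general solution just described.
* **Continuation** [G1, Theorem 1.4]. The flow continues while $|\mathrm{Rm}|$ and $|\mathcal A|$ are bounded. In dimension three a bound on $|\mathrm{Rm}|$ suffices [G2].

Li [Li] studies long-time behaviour under rotational symmetry. Other boundary conditions are treated by Chow [C] (arbitrary smooth initial metric, totally geodesic boundary for $t>0$) and Jouttijärvi [J]. Deruelle, Schulze and Simon [DSS] solve a Dirichlet problem for the Ricci–DeTurck flow with $C^0$ data. Without boundary, the $C^0$ theory is due to Simon [Si], Koch–Lamm [KL] and Burkhardt-Guim [B], and continuation under a Ricci bound to Šešum [Se].

### New results

Let $g_0$ be a continuous metric. Boundary data $(\gamma,\eta)$, smooth for $t>0$, are *admissible* if, as $t\to0$, $\gamma(t)$ converges uniformly to a metric conformal to $g_0^T$, and
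$$t^{1/2}|\nabla\gamma|+t|\nabla^2\gamma|+t|\partial_t\gamma|+t^{1/2}|\eta|+t|\nabla\eta|+t^{3/2}|\partial_t\eta|\to0$$
uniformly, with respect to a fixed smooth metric.

Data that are smooth up to $t=0$ are admissible as soon as $[\gamma(0)]=[g_0^T]$. Every continuous $g_0$ has admissible data, for example $\gamma=e^{t\Delta}g_0^T$ and $\eta=0$.

**Theorem 1 (existence and uniqueness).** Let $g_0$ be continuous and $(\gamma,\eta)$ admissible.

(a) For some $T>0$ there are a smooth solution $G$ of (1) on $M\times(0,T]$ and a smooth family $\phi_t\in\mathrm{Diff}_\partial$ with $\phi_t^*G(t)\to g_0$ uniformly as $t\to0$.

(b) Let $G'$ be any smooth solution of (1) on $M\times(0,T']$ such that $\phi_j^*G'(t_j)\to g_0$ uniformly for some $t_j\to0$ and $\phi_j\in\mathrm{Diff}_\partial$. Then there is $\chi\in\mathrm{Diff}_\partial$ with $G=\chi^*G'$ on the common time interval.

Part (b) assumes no curvature bound. It is new even for smooth data, where it shows that the flow of [G1] is canonical.

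For the quantitative statement, fix $\alpha\in(\frac12,1)$. Write $C^\lambda$ for the parabolic Hölder space $C^{\lambda,\lambda/2}$. For a function on $\Omega\times(0,T]$, put
$$\|u\|_\lambda=\sup_{0<t\le T}\|u(\sqrt t\,\cdot,t\,\cdot)\|_{C^\lambda(t^{-1/2}\Omega\times[1/2,1])}.$$

Let $\mathbb H=\{(x^0,y)\in\mathbb R\times\mathbb R^n:x^0\ge0\}$. A complete smooth metric $h$ is *$r$-regular* if each $p\in M$ has a chart onto $B_r(x_p)\cap\mathbb H$, sending $p$ to $x_p$, in which
$$h(x_p)=\delta,\qquad \tfrac12\delta\le h\le2\delta,\qquad r|\partial h|+r^2|\partial^2h|\le1.$$
On a compact manifold every smooth metric is $r$-regular for some $r$. In these charts we express tensors in the $h$-orthonormal frame obtained from $\partial_1,\dots,\partial_n,\partial_0$ by Gram–Schmidt. Norms on $M$ and $\partial M$ are suprema over the charts. We encode $[\gamma]$ by the trace-free tensor
$$k=\frac{n\gamma}{\operatorname{tr}_{h^T}\gamma}-h^T.$$

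**Theorem 2 (existence time).** There are $\varepsilon_*,C>0$, depending only on $n$ and $\alpha$, with the following property. Suppose $h$ is $r$-regular, $(\gamma,\eta)$ is admissible on $(0,T]$, and
$$E:=\|g_0-h\|_\infty+\|k\|_\alpha+\sup\sqrt t\,|\eta|+\sqrt T/r\le\varepsilon_*.$$
Then the flow of Theorem 1 exists on all of $(0,T]$, and $\phi_t$ can be chosen with $\|\phi_t^*G-h\|_\alpha\le CE$. The corresponding statement is false for every $\alpha\in(0,\frac12)$.

Let $i_b$ denote the width of the largest collar on which the normal exponential map of $\partial M$ is a diffeomorphism.

**Theorem 3 (geometric form).** Let $(\Sigma,\sigma)$ be a closed Riemannian $n$-manifold and let $K\ge1$. There is $T=T(\Sigma,\sigma,\alpha,K)>0$ with the following property. Let $(M,g_0)$ be smooth with $\partial M=\Sigma$. Let $\gamma,\eta$ be smooth on $\Sigma\times[0,1]$, with $\gamma$ normalized by $\gamma(0)=g_0^T$. Suppose
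$$\operatorname{Ric}(g_0)\ge-Kg_0,\quad \mathcal H(g_0)\ge-K,\quad i_b\ge K^{-1},\quad \operatorname{inj}(x)\ge K^{-1}\min\{1,\operatorname{dist}(x,\Sigma)\},$$
$$\gamma\ge K^{-1}\sigma,\qquad \|\gamma\|_{C^\alpha(\Sigma\times[0,1])}+\sup|\eta|\le K.$$
Then the flow exists on $(0,T]$.

The hypotheses of [G1, Theorem 1.2] imply these, because they bound the conformal factor between $g_0^T$ and $\gamma(0)$ in $C^{1,\epsilon}$ [G1, proof of Lemma 5.1]. Theorem 3 removes the upper Ricci bound, the intrinsic boundary curvature bounds, the diameter bound and the condition $\mathcal H(g_0)=\eta(0)$. It also controls no derivative of $\gamma$ and no modulus of continuity of $\eta$. The bound on $i_b$ is necessary [G1, Section 6].

**Theorem 4 (continuation).** Let $G$ be a smooth solution of (1) on $M\times(0,T)$, $T<\infty$, whose boundary data are smooth past time $T$. If $G(t)$ converges uniformly to a continuous metric as $t\to T$, then $G$ extends smoothly past $T$. In particular it extends if
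$$\int_{T/2}^T\sup_M|\operatorname{Ric}(G(t))|\,dt<\infty.$$

We work in a scale-invariant space modelled on [KL]. The boundary conditions couple the components of the metric, so they cannot be handled by reflection. We estimate their Poisson kernels directly, at two levels of regularity. The higher level gives Theorems 1 and 4, and the lower gives Theorems 2 and 3.

Standard scalar parabolic estimates [LSU] are used freely. From [G1] we use only *forward uniqueness*: smooth solutions of (1) that agree at one time agree afterwards. Unless stated otherwise, $C$ depends only on $n$ and $\alpha$.

## 2. The linear problem on a half-space

Indices $\mu,\nu$ run over $0,\dots,n$, and $i,j$ over $1,\dots,n$. We write $\partial$ for the spatial gradient. The symbol $\partial^I$ denotes a space-time derivative of parabolic order $|I|$, so that $\partial_t$ counts twice.

For a symmetric 2-tensor $u$, let $\mathcal Du$ be the trace-free part of $(u_{ij})$. Let $\mathcal Nu=(\beta(u),\dot{\mathcal H}(u))$, where
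$$\beta(u)_\nu=\partial_\mu u_{\mu\nu}-\tfrac12\partial_\nu u_{\mu\mu},\qquad \dot{\mathcal H}(u)=\partial_iu_{0i}-\tfrac12\partial_0u_{ii}.$$
For data $z=(u_0,f,F,a,b)$ with $a$ trace-free, consider
$$\partial_tu-\Delta u=f+\operatorname{div}F,\qquad u(0)=u_0,\qquad \mathcal Du=a,\quad \mathcal Nu=b\ \text{ on }\partial\mathbb H.\tag{2}$$
Define
$$\|b\|_B=\sup_{0<t\le T}\sqrt t\,\|b(\sqrt t\,\cdot,t\,\cdot)\|_{C^\alpha(t^{-1/2}\Omega\times[1/2,1])},\qquad \|f\|_{\rm Car}=\sup_{x,\ \rho\le\sqrt T}\rho^{-d}\int_0^{\rho^2}\!\!\int_{B_\rho(x)\cap\Omega}|f|,$$
$$\|u\|_X=\|u\|_{1+\alpha}+\big\||\partial u|^2\big\|_{\rm Car}^{1/2},$$
$$\|z\|_Z=\|u_0\|_\infty+\sup t|f|+\|f\|_{\rm Car}+\|F\|_B+\big\||F|^2\big\|_{\rm Car}^{1/2}+\|a\|_{1+\alpha}+\|b\|_B.$$

A solution is a $u\in X$ that satisfies the boundary conditions for $t>0$. In the interior, its extension by zero to $t<0$ must satisfy $\partial_tu-\Delta u=f+\operatorname{div}F+u_0\delta_{t=0}$ as a distribution. The norms are invariant under the parabolic scaling of (2), so we take $T=1$.

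We use an elementary summation fact, for $\lambda\in\{\alpha,1+\alpha\}$:

**(S)** If $|\partial^Iw_l|\le2^{l(|I|-\lambda)}$ for all $l\ge0$ and $|I|\le3$, then $\|\sum_l w_l\|_{C^\lambda}\le C$.

To see this, split the sum where $2^{-l}$ equals the parabolic distance between the two points being compared.

For the lower level of regularity, put $\omega=t^{-1/2}\max\{1,(\sqrt t/|x^0|)^{1-\alpha}\}$ and consider the condition
$$|F|\le\Lambda\omega,\qquad |f|\le\Lambda\omega^2,\qquad \|f\|_{\rm Car}+\big\||F|^2\big\|_{\rm Car}^{1/2}\le\Lambda.\tag{3}$$
Since $\alpha>1/2$, the function $\omega^2$ is integrable across $x^0=0$.

**Lemma 2.1** (compare [KL]). Let $z\in Z$. Extend $u_0,f,F$ evenly to $\mathbb R^d$, and let $v$ be the whole-space solution given by Duhamel's formula. Then $\|v\|_X\le C\|z\|_Z$. If (3) holds, then also $\|v\|_\alpha\le C(\|u_0\|_\infty+\Lambda)$.

*Proof.* Normalize the relevant right-hand side to be $C$. By scaling, it suffices to prove the Hölder bounds for $t\in[\frac12,1]$. Split the sources into a part supported in $t\le\frac14$ and a part supported in $t\ge\frac18$.

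For $u_0$ and the first part, each derivative of the heat kernel $\Gamma$ is bounded by a multiple of $e^{-|x-x'|}$. Summing the Carleson bounds over unit balls bounds all derivatives of their contribution.

For the second part, decompose $\Gamma=\sum_{l\ge0}\Gamma_l$ smoothly in time, with $\Gamma_l$ supported where $t\sim4^{-l}$. Put $v_l=\Gamma_l*f+\partial\Gamma_l*F$. In the first case $f$ is bounded, $F$ is $C^\alpha$, and $\partial\Gamma_l$ has zero spatial mean. Hence $|\partial^Iv_l|\le C2^{l(|I|-1-\alpha)}$.

In the second case, use that a Gaussian average of $|x^0|^{-c}$ at scale $\rho$ is $O(\rho^{-c})$ for $0<c<1$. This gives $|\partial^Iv_l|\le C2^{l|I|}(2^{-2\alpha l}+2^{-\alpha l})$. In both cases (S) applies.

Finally, test the equation with $\chi^2v$, where $\chi$ is a cutoff for $B_\rho\subset B_{2\rho}$. We obtain
$$\int_0^{\rho^2}\!\!\int_{B_\rho}|\partial v|^2\le C\rho^d\|v\|_\infty^2+C\int_0^{\rho^2}\!\!\int_{B_{2\rho}}\big(\|v\|_\infty|f|+|F|^2\big),$$
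which is the Carleson bound. ∎

A *bump of scale $\rho$* is a smooth function $\varphi$ on $\mathbb R^n\times\mathbb R$, supported in a parabolic ball of radius $\rho$, with $|\partial^I\varphi|\le\rho^{-n-2-|I|}$ for $|I|\le2$. The $C^{\alpha-1}$ norm of $b$ is the supremum of $\rho^{1-\alpha}|\int b\varphi|$ over bumps with $\rho\le1$. For locally bounded $b$ on $\partial\mathbb H\times(0,1]$, extended by zero to $t>1$, its weighted version is
$$\|b\|_-=\sup t^{\alpha/2}\rho^{1-\alpha}\Big|\int b\varphi\Big|,$$
taken over bumps centred at a time $t>0$ with $\rho\le\sqrt t/2$. We have
$$\|b\|_-\le C\sup\sqrt t\,|b|,\qquad \|cb\|_-\le C\|c\|_\alpha\|b\|_-.\tag{4}$$

The first bound is immediate. The second follows from Young's argument. Extend $c$ constantly past the final time, normalize both norms to $1$, and scale so that $\varphi$ is centred at time $1$. Let $c_l$ be a mollification of $c$ at scale $\rho_l=2^{-l-1}\rho$. By a partition of unity, $(c_{l+1}-c_l)\varphi$ is a combination of bumps of scale $\rho_l$ whose coefficients have absolute sum at most $C\rho_l^\alpha$. Hence
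$$\Big|\int cb\varphi\Big|\le C\rho^{\alpha-1}+C\sum_l\rho_l^{2\alpha-1}\le C\rho^{\alpha-1}.$$

**Lemma 2.2.** For $z=(0,0,0,a,b)\in Z$, problem (2) has a unique solution $w$. It satisfies
$$\|w\|_X\le C\|z\|_Z,\qquad \|w\|_\alpha\le C(\|a\|_\alpha+\|b\|_-).$$

*Proof. Uniqueness.* Let $u$ have zero data. Mollify it in $y$ and, using only past values, in $t$. The result is caloric, bounded with bounded gradient, vanishes for $t\le0$, and satisfies the homogeneous boundary conditions. So we may assume that $u$ has these properties.

Note that $\beta_0-\dot{\mathcal H}=\frac12\partial_0u_{00}$. Uniqueness for the scalar Dirichlet and Neumann problems therefore gives $u_{ij}=\psi\delta_{ij}$ and $u_{00}=0$ throughout $\mathbb H$. The functions
$$\dot{\mathcal H}=\partial_iu_{0i}-\tfrac n2\partial_0\psi,\qquad \beta_i=\partial_0u_{0i}-\tfrac{n-2}2\partial_i\psi\tag{5}$$
are bounded and caloric with zero initial and boundary values, so they vanish identically. Thus $n\partial_0^2\psi=(n-2)\Delta_y\psi$. On each slice $x^0=\text{const}>0$ we get $\partial_t\psi=\frac{2(n-1)}n\Delta_y\psi$, so $\psi=0$. Then $\partial_0u_{0i}=0$, and so $u_{0i}=0$.

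*Kernels.* For $\operatorname{Re}p\ge0$ and $(\xi,p)\ne0$, put $\tau=(p+|\xi|^2)^{1/2}$. Then $\operatorname{Re}\tau\ge c(|\xi|+|p|^{1/2})$. On functions $e^{pt+i\xi\cdot y-\tau x^0}\hat u$, the operator $(\mathcal D,\mathcal N)$ acts by a square matrix $L(\xi,p)$.

For an element of its kernel, the elimination above gives $\hat u_{00}=0$ and $(np+2(n-1)|\xi|^2)\hat\psi=0$. Since $n\ge2$, we get $\hat\psi=0$ and then $\hat u=0$. So $L$ is invertible, as in [G1, Section 3]. Write $L^{-1}=(L_0,L_1)$, with the two blocks acting on $a$ and $b$. The block $L_m$ is smooth, holomorphic in $p$, and parabolically homogeneous of degree $-m$.

Let $P^m(x^0,y,t)$ be the inverse Fourier transform of $e^{-\tau x^0}L_m$ over $\xi\in\mathbb R^n$, $p\in i\mathbb R$. For $x^0>0$ it is caloric. It vanishes for $t<0$, as one sees by closing the $p$-contour to the right.

Let $P^m_l$, $l\in\mathbb Z$, be its parabolic Littlewood–Paley pieces in $(y,t)$. All their $(y,t)$-moments vanish. With $\varrho=x^0+|y|+|t|^{1/2}$, scaling and summation give, for every $J$,
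$$|\partial^IP_l^m|\le C_{I,J}\,2^{l(n+2-m+|I|)}(1+2^l\varrho)^{-J},\qquad |\partial^IP^m|\le C_I\,\varrho^{-(n+2-m+|I|)}.\tag{6}$$

*Data at unit scale.* Suppose $(a,b)$ is supported in $\frac12\le t\le2$ and has norm at most $1$ in $C^\lambda\times C^{\lambda-1}$, where $\lambda\in\{\alpha,1+\alpha\}$. Put $w=P^0*a+P^1*b=\sum_l w_l$.

For $l\ge0$, the vanishing moments, the definition of $C^{\alpha-1}$ and (6) give $|\partial^Iw_l|\le C2^{l(|I|-\lambda)}$. For $l<0$, decompose the strip $\mathbb R^n\times[\frac12,2]$ by a unit-scale partition of unity. This gives $|\partial^Iw_l|\le C2^l$. The same decomposition can be used with the second bound in (6). Together these yield
$$\|w\|_{C^\lambda}\le C,\qquad |\partial^Iw|\le C(x^0+\sqrt t)^{-1-|I|}\quad\text{if }t\ge4\text{ or }x^0\ge1.\tag{7}$$

When $\lambda=1+\alpha$, the series and its spatial gradient converge uniformly. On the boundary, $(\mathcal D,\mathcal N)w_l$ is the $l$-th Littlewood–Paley piece of $(a,b)$. These pieces sum to $(a,b)$, because the data are uniformly continuous with bounded time support. So $w$ satisfies the boundary conditions.

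*General data.* Normalize $\|z\|_Z=1$ and extend the data constantly past $t=1$. Decompose them on $(0,1]$ into pieces supported in $[s/2,2s]$, for $s=1,\frac12,\frac14,\dots$. The corresponding solution $w^s$ vanishes for $t\le s/2$. By (7) it is bounded in $C^{1+\alpha}$ at scale $\sqrt s$, and
$$|\partial^Iw^s|\le C\sqrt s\,(x^0+\sqrt t)^{-1-|I|}\quad\text{if }t\ge4s\text{ or }x^0\ge\sqrt s.$$

On $[t/2,t]$, only boundedly many pieces with $s>t/8$ are nonzero. The others contribute at most $C\sum_{s\le t/8}\sqrt{s/t}\le C$. Thus $w=\sum w^s$ has $\|w\|_{1+\alpha}\le C$.

For $x^0\ge2\sqrt t$ we also get $|w|\le C\sqrt t/x^0$ and $|\partial w|\le C\sqrt t/(x^0)^2$. The first bound gives $w(0)=0$. The second gives $\int_0^\infty|\partial w|^2dx^0\le Ct^{-1/2}$, and hence the Carleson bound.

Since $P^m$ vanishes for $t<0$, extending $b$ by zero instead does not change $w$ for $t\le1$. The same summation with $\lambda=\alpha$ then proves the second estimate. ∎

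Subtracting the function $v$ of Lemma 2.1, we conclude that (2) has a unique solution for every $z\in Z$, and
$$\|u\|_X\le C\|z\|_Z.\tag{8}$$

**Lemma 2.3.** Let $u$ solve (2) with $z\in Z$ satisfying (3). Then
$$\textstyle\sum_i\|\partial_iu\|_-+\|\partial_0u+F^0\|_-\le C(\|u\|_\alpha+\Lambda),\tag{9}$$
$$\|u\|_\alpha\le C\big(\|u_0\|_\infty+\Lambda+\|F^0\|_-+\|a\|_\alpha+\|b\|_-\big).\tag{10}$$

*Proof.* Scale so that the bump $\varphi$ is centred at time $1$, and call the new final time $T$. Let $c$ be a value of $u$ on its support. The tangential estimate follows from $\int\varphi\,\partial_iu=-\int(u-c)\partial_i\varphi$.

Put $\Phi=\varphi\,\zeta(x^0/\rho)$, where $\zeta=1$ near $0$ and $\zeta=0$ on $[1,\infty)$. The equation gives
$$\int_{\partial\mathbb H\times(0,T]}(\partial_0u+F^0)\varphi=\iint\big[(u-c)(\partial_t+\Delta)\Phi-F\cdot\partial\Phi+f\Phi\big]-\int_{t=T}(u-c)\Phi.$$
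The terms containing $u-c$ are at most $C\|u\|_\alpha\rho^{\alpha-1}$. The other two are at most $C\Lambda\rho^{\alpha-1}$ and $C\Lambda\rho^{2\alpha-1}$. This proves (9).

Applying (9) to $v$ from Lemma 2.1 gives $\|\mathcal Nv\|_-\le C(\|u_0\|_\infty+\Lambda+\|F^0\|_-)$. The second estimate of Lemma 2.2, applied to $u-v$, now gives (10). ∎

## 3. The Ricci–DeTurck problem

In this section $(M,h)$ is $r$-regular and may be noncompact. Let $\nabla$ be the connection of $h$. The analogue of (2) on $M$ is obtained by replacing $\partial$ with $\nabla$.

**Lemma 3.1.** If $\sqrt T/r$ is small in terms of $n$ and $\alpha$, the linear problem on $M$ is uniquely solvable, and (8) holds.

*Proof.* Scale to $T=1$. Let $R$ be large and assume $r\ge R^2$. By the transformation law for Christoffel symbols, transition maps have uniformly bounded derivatives of orders one to three. Hence the norms in overlapping charts are uniformly comparable.

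On $B_{10R}(x_p)\cap\mathbb H$, the metric and the frame are Euclidean up to $O(1/R)$ in $C^2$. In frame components we therefore have $\mathcal D_h=\mathcal D$ and
$$\Delta_hu=\Delta u+\partial(e\,\partial u)+e\,\partial u+e'u,\quad \operatorname{div}_hF=\operatorname{div}F+\partial(eF)+eF,\quad \mathcal N_hu=\mathcal Nu+e\,\partial u+eu.$$
Here $e$ and $e'$ denote time-independent coefficients that are $O(1/R)$ in $C^1$ and $C^0$ respectively.

Take a maximal $R$-separated set of points $p$, and a partition of unity $\chi_p$ supported in the balls $B_{3R}(x_p)$. Take cutoffs $\tilde\chi_p$ supported in $B_{5R}(x_p)$ and equal to $1$ on $B_{4R}(x_p)$. The overlap is at most $C$, and we can arrange that the first two derivatives of all these functions are $O(1/R)$.

If $u$ solves the problem on $M$, then $\chi_pu$ solves (2) with data of norm at most $C\|z\|_Z+CR^{-1}\|u\|_X$. For large $R$, (8) gives the estimate on $M$, and hence uniqueness.

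For existence, let $u_p$ solve (2) with data $\chi_pz$, and put $Sz=\sum\tilde\chi_pu_p$. By the formulas above, $Sz$ solves the problem on $M$ with data $z+\mathcal Ez$, where $\mathcal E:Z\to Z$ is linear and $\|\mathcal E\|\le C/R$. Then $S(1+\mathcal E)^{-1}z$ is the required solution. ∎

Put $W=g^{\mu\nu}(\Gamma(g)_{\mu\nu}-\Gamma(h)_{\mu\nu})$ and consider
$$\partial_tg=-2\operatorname{Ric}(g)+\mathcal L_Wg,\quad g(0)=g_0;\qquad W=0,\ \ [g^T]=[\gamma],\ \ \mathcal H(g)=\eta\ \text{ on }\partial M.\tag{11}$$
For $u=g-h$, this is the linear problem with data $z(u)$ given by $u_0=g_0-h$ and
$$\begin{aligned}F&=(g^{-1}-h^{-1})\nabla u,& f&=q*\nabla u*\nabla u+q*\mathrm{Rm}(h),\\ a&=\big(1+\tfrac1n\operatorname{tr}u^T\big)k,& b&=(0,\eta)+q*u*\nabla u+q*\mathcal A(h).\end{aligned}\tag{12}$$
Here $q$ denotes universal analytic functions of the frame components of $u$, and $*$ denotes contractions.

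The first line of (12) is the usual form of the equation [Shi, KL]. The formula for $a$ restates $g^T=\frac1n(\operatorname{tr}_{h^T}g^T)(h^T+k)$. The formula for $b$ follows from $W=\beta_h(u)+q*u*\nabla u$ and
$$\mathcal A(g)=|\mathbf n|_g^{-1}\big(\mathcal A(h)-\mathbf n(\Gamma(g)-\Gamma(h))^T\big),$$
where $\mathbf n$ is the outward $h$-unit conormal. We interpret (11) through (12).

**Proposition 3.2.** There are $0<\varepsilon<\kappa$, depending only on $n$ and $\alpha$, with the following property. Suppose $g_0\in L^\infty$ and
$$D:=\|g_0-h\|_\infty+\|k\|_{1+\alpha}+\|\eta\|_B+\sqrt T/r\le\varepsilon.$$

(a) Problem (11) has a unique solution with $\|u\|_X\le\kappa$, and $\|u\|_X\le CD$.

(b) Solutions for two such sets of data satisfy
$$\|g-g'\|_X\le C\big(\|g_0-g_0'\|_\infty+\|k-k'\|_{1+\alpha}+\|\eta-\eta'\|_B\big).$$

(c) For $0<s<T$, the shift $u(s+\cdot)$ has $X$-norm at most $\kappa$.

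(d) If $\gamma$ and $\eta$ are smooth for $t>0$, then $g$ is smooth on $M\times(0,T]$.

*Proof.* Take $T=1$. By the definitions, $X$ is a Banach algebra. Multiplication by its elements is bounded on the $f$, $F$, $a$ and $b$ components of $Z$. The norms used for $F$ and $b$, evaluated on $\nabla u$, are at most $C\|u\|_X$. By Cauchy–Schwarz, the norm used for $f$, evaluated on $\nabla u*\nabla u'$, is at most $C\|u\|_X\|u'\|_X$. So on a small ball of radius $\kappa$ in $X$,
$$\|z(0)\|_Z\le CD,\qquad \|z(u)-z(u')\|_Z\le C(\kappa+D)\|u-u'\|_X.\tag{13}$$
Choose $\kappa$ small, and then $\varepsilon$. By Lemma 3.1, the map sending $u$ to the solution with data $z(u)$ is a $\frac12$-contraction of this ball. This proves (a) and (b).

Forward time shifts do not increase $\|\cdot\|_{1+\alpha}$ or $\|\cdot\|_B$. In the Carleson integral over $[s,s+\rho^2]$, use the original Carleson bound for $t\le\rho^2$, and $|\partial u|^2\le C\|u\|_X^2/t$ for $t\ge\rho^2$. This gives $\|u(s+\cdot)\|_X\le C\|u\|_X$. So (c) holds after decreasing $\varepsilon$.

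For (d) we use Solonnikov's theorem [So], [LSU, Chapter VII]. Consider a second-order parabolic system on $\mathbb H$ whose boundary conditions satisfy the complementing condition uniformly, with data vanishing near $t=0$. Let $m\ge1$. Suppose the coefficients and data are $C^{m-1+\alpha}$ in the equation, $C^{m+\alpha}$ in the first-order boundary conditions, and $C^{m+1+\alpha}$ in the zeroth-order ones. Then there is a $C^{m+1+\alpha}$ solution with zero initial value.

In a chart as in Lemma 3.1, regard (11) as a linear system with operators
$$\partial_t-\partial_\mu g^{\mu\nu}\partial_\nu,\qquad \mathcal D-\tfrac1nk\operatorname{tr}(\cdot)^T,\qquad \mathcal N+c(x,u)\,\partial.$$
Cut off their differences from the flat operators to obtain a system $\mathcal P$ on $\mathbb H$. These differences have coefficients of size $O(\kappa+1/R)$ in $X$. If $\kappa$ and $1/R$ are small, $\mathcal P$ has at most one solution in $X$, by (8). It also satisfies the complementing condition, because $L$ is invertible and the condition is open.

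Suppose $u$ is locally $C^{m+\alpha}$ for $t>0$, which is known for $m=1$. Let $\zeta$ be a space-time cutoff that vanishes near $t=0$ and is supported where the operators were not altered. Then $\mathcal P$ and $\mathcal P(\zeta u)$ have the regularity required by Solonnikov's theorem. The resulting $C^{m+1+\alpha}$ solution lies in $X$, so it equals $\zeta u$. Induction proves (d). ∎

In case (d), solve $\partial_t\psi_t=-W\circ\psi_t$ with $\psi_T=\mathrm{id}$. The field $W$ is bounded on compact subintervals of $(0,T]$ and vanishes on $\partial M$. So $\psi_t\in\mathrm{Diff}_\partial$, and $\psi_t^*g(t)$ solves (1). We call it the *associated Ricci flow*. In particular, (1) is solvable on complete noncompact manifolds under the hypotheses of Proposition 3.2(d).

## 4. Proofs of Theorems 1 and 4

From now on $M$ is compact. For admissible data, $k(t)$ converges uniformly to the tensor $k_0$ determined by $g_0^T$. By interpolation,
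$$\|k\|_{1+\alpha}\to\|k_0\|_\infty,\qquad \|\eta\|_B\to0\qquad\text{as }T\to0.\tag{14}$$

**Lemma 4.1.** If the data in Proposition 3.2 are admissible, then $g(t)\to g_0$ uniformly as $t\to0$.

*Proof.* Choose a smooth time-independent $\bar u$ with $\|\bar u-u_0\|_\infty\le\delta$, where $\delta$ is small. Compute norms on $(0,S]$ and let $S\to0$. Then $\|\bar u\|_X\to\|\bar u\|_\infty<\kappa$.

The tensor $\bar u$ solves the linear problem with data $z(\bar u)+e$, where $e$ has zero $F$-component. Its other components are as follows.

* The initial component is at most $\delta$.
* The $f$-component is a fixed bounded function, so its norm is $o(1)$.
* The $b$-component is a fixed smooth function minus $(0,\eta)$, so its norm is $o(1)$.
* The $a$-component has norm at most $C\delta+o(1)$, because $\mathcal Du_0=(1+\frac1n\operatorname{tr}u_0^T)k_0$.

Lemma 3.1 and (13) give $\|u-\bar u\|_X\le C\delta+o(1)$. Now let $\delta\to0$. ∎

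**Lemma 4.2.** Let smooth data satisfy $D\le\varepsilon$, and let $\hat G$ be the associated Ricci flow. Let $G$ be a smooth solution of (1) on $M\times[0,S]$, $S\le T$, with $G(0)=g_0$. Then $G=\chi^*\hat G$ on $(0,S]$ for some $\chi\in\mathrm{Diff}_\partial$.

*Proof.* Extend $(M,h)$ to a closed manifold, embedded isometrically in Euclidean space. Solve the harmonic map heat flow $\partial_t\Phi=\Delta_{G(t),h}\Phi$, with $\Phi$ equal to the inclusion $\iota$ at $t=0$ and on $\partial M$. This semilinear Dirichlet problem has a short-time solution in $W_p^{2,1}$, $p>d+2$ [H].

The difference $v=\Phi-\iota$ vanishes on the parabolic boundary. It solves $(\partial_t-\Delta_G)v=Q(x,t,v,\nabla v)$, with $Q$ smooth and $\nabla v$ bounded. The maximum principle gives $|v|\le C't$. Local $L^p$ and Schauder estimates at scale $\sqrt t$ then give
$$|\partial^Iv|\le C'_I\,t^{1-|I|/2},$$
with constants depending on $G$ and $h$.

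So for small $t$ the map $\Phi_t$ is $C^1$-close to $\iota$ and fixes $\partial M$. Hence $\Phi_t\in\mathrm{Diff}_\partial$. The metric $\tilde g=(\Phi_t)_*G(t)$ satisfies $|\partial^I(\tilde g-g_0)|\le C'_It^{(1-|I|)/2}$. Therefore $\|\tilde g-h\|_X<\kappa$ on a short interval.

Since $\partial_t\Phi=-W(\tilde g)\circ\Phi$, the metric $\tilde g$ solves (11), including the condition $W=0$ on $\partial M$. By Proposition 3.2(a), $\tilde g=g$ on this interval. There $\Phi_t$ and $\psi_t$ solve the same ODE, so $\chi=\psi_t^{-1}\circ\Phi_t$ is independent of $t$, and $G=\chi^*\hat G$. Forward uniqueness extends this equality to $(0,S]$. ∎

**Proof of Theorem 1.** Choose a smooth $h$ uniformly close to $g_0$. Since $\|k_0\|_\infty\le C\|g_0-h\|_\infty$, (14) gives $D<\varepsilon$ for small $T$. Let $g$ solve (11), and let $G$ be the associated Ricci flow. Lemma 4.1 proves (a), with $\phi_t=\psi_t^{-1}$.

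For (b) we use $C^0$ stability, as Burkhardt-Guim [B] does on closed manifolds. For large $j$, let $g_j$ be the solution of (11) on $(t_j,T]$ starting from $\phi_j^*G'(t_j)$. By Proposition 3.2(c), the restriction of $g$ to $(t_j,T]$ is the solution starting from $g(t_j)$. The two have the same boundary data, so
$$\sup_{t_j<t\le T}\|g_j(t)-g(t)\|_\infty\le C\|\phi_j^*G'(t_j)-g(t_j)\|_\infty\to0.$$

Fix $0<s<\min\{T,T'\}$. By Lemma 4.2, $g_j(s)$ is a pullback of $G'(s)$ by an element of $\mathrm{Diff}_\partial$. Hence there are $\chi_j\in\mathrm{Diff}_\partial$ with $\chi_j^*G'(s)\to G(s)$ uniformly.

By Arzelà–Ascoli, a subsequence of $\chi_j$ converges to a distance-preserving bijection $\chi_s:(M,G(s))\to(M,G'(s))$ fixing $\partial M$. It is smooth in the interior by the Myers–Steenrod theorem. It preserves the distance to $\partial M$ and the nearest boundary point, so it is the identity in the normal collar coordinates of the two metrics. Thus $\chi_s\in\mathrm{Diff}_\partial$.

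Forward uniqueness gives $\chi_s^*G'(t)=G(t)$ for $t\ge s$. An isometry of the connected manifold $M$ that fixes $\partial M$ pointwise is the identity. So $\chi_s$ is independent of $s$. ∎

**Proof of Theorem 4.** Choose a smooth $h$ close to $\lim_{t\to T}G(t)$. The boundary metric of this limit is conformal to $\gamma(T)$, and the boundary data are smooth near time $T$. So there is $S>0$ such that, for every $t_0<T$ close to $T$, the data $(G(t_0),\gamma(t_0+\cdot),\eta(t_0+\cdot))$ satisfy $D\le\varepsilon$ on $(0,S]$.

Take $t_0>T-S$. By Lemma 4.2 and forward uniqueness, a fixed pullback of the associated Ricci flow agrees with $G$ on $(t_0,T)$. It extends $G$ past $T$.

Finally, $|\partial_t\log G(V,V)|\le2|\operatorname{Ric}|$ for every $V\neq0$. So the integral condition implies uniform convergence to a continuous metric. ∎

## 5. Proof of Theorem 2

**Proposition 5.1.** There is $\kappa_1=\kappa_1(n,\alpha)>0$ with the following property. Let $g=h+u$ solve (11), with $u\in X$ smooth for $t>0$. If $N:=\|u\|_\alpha+\sqrt T/r\le\kappa_1$, then $N\le CE$.

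The norm $\|u\|_X$ is not assumed to be small.

*Proof.* Scale to $T=1$. Let $R$ be large and $\kappa_1\le R^{-2}$, and work in $B_{10R}(x_p)\cap\mathbb H$. In frame components,
$$\partial_tu=\partial_\mu(g^{\mu\nu}\partial_\nu u)+f_0,\qquad |f_0|\le C(|\partial u|^2+r^{-2}).\tag{15}$$
The same bound holds for the equation in nondivergence form. On the boundary,
$$\mathcal Nu=(0,\eta)+c\,\partial u+O(1/r).\tag{16}$$
The coefficients satisfy $\|c\|_\alpha+\|g^{\mu\nu}-\delta^{\mu\nu}\|_\alpha\le C(N+1/R)$.

*Step 1: $|\partial u|\le CN\omega$.* At a point $(x,t)$, rescale the backward cylinder of radius $\varrho=\frac12\min\{x^0,\sqrt t\}$ to unit size. The oscillation of $u$ there and the rescaled term $\varrho^2r^{-2}$ are both at most $\theta:=CN(\varrho/\sqrt t)^\alpha$.

Let $\ell(P)$ be the radius of the largest backward cylinder at $P$ contained in the unit cylinder. Let $\Theta=\max\ell|\partial u|$, attained at $P_0$. For $0<s\le\frac12$ we have $|\partial u|\le2\Theta/\ell(P_0)$ on the cylinder of radius $s\ell(P_0)$ at $P_0$. The interior $W^{2,1}_p$ estimate applies there, because $g^{\mu\nu}$ is close to $\delta^{\mu\nu}$. It gives
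$$s\Theta\le C\theta+C(s\Theta)^2\qquad\text{for all }0<s\le\tfrac12.$$
For small $\theta$, continuity in $s$ forces $\Theta\le C\theta$. Scaling back proves the claim.

*Step 2: $\||\partial u|^2\|_{\rm Car}\le CN^2$.* We have $\int_0^{2\sqrt t}\omega^2dx^0\le Ct^{-1/2}$, so Step 1 handles the layer $x^0\le2\sqrt t$.

Outside the layer, test (15) with $\zeta^2u$. Here $\zeta$ is the product of a cutoff for $B_\rho\subset B_{2\rho}$ and a function of $x^0/\sqrt t$ that is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. The term $|u||\partial u|^2$ can be absorbed. Also
$$\int_0^{\rho^2}\!\!\int\big(|\partial\zeta|^2+|\partial_t\zeta|\big)\le C\rho^d+C\rho^n\int_0^{\rho^2}t^{-1/2}dt\le C\rho^d.$$
Thus $\iint\zeta^2|\partial u|^2\le CN^2\rho^d$.

*Step 3: the boundary terms.* Let $\chi$ be a cutoff for $B_R(x_p)\subset B_{2R}(x_p)$, with first two derivatives $O(1/R)$. Then $U=\chi u$ solves (2) with
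$$F^\mu=\chi(g^{\mu\nu}-\delta^{\mu\nu})\partial_\nu u-u\,\partial_\mu\chi,\qquad f=\chi f_0-g^{\mu\nu}\partial_\mu\chi\,\partial_\nu u.$$
By Steps 1 and 2, condition (3) holds with $\Lambda=CN(N+1/R)$.

Observe that $\partial_0U+F^0=\chi g^{0\nu}\partial_\nu u$. By (9), this quantity and each $\chi\partial_iu$ have $\|\cdot\|_-$ norm at most $CN$. Solving for $\chi\partial_0u$ and using (4) gives $\|\chi\partial u\|_-\le CN$. Using (4) again, with (16) and (12), we get
$$\|F^0\|_-\le C\Lambda,\qquad \|\mathcal NU\|_-\le C(E+\Lambda),\qquad \|\mathcal DU\|_\alpha\le CE.$$
Now (10) gives $\|U\|_\alpha\le C(E+\Lambda)$. Taking the supremum over $p$,
$$N\le CE+CN(N+1/R).$$
Choose $R$ large, and then $\kappa_1$ small, to absorb the last term. ∎

**Existence up to time $T$.** We may assume $\kappa_1\le\varepsilon/4$. Take $\varepsilon_*$ much smaller than $\kappa_1$, and let $N(S)$ denote $N$ computed on $(0,S]$. By (14) and Proposition 3.2, there is a solution $g$ on a short interval with $N(S)\le\kappa_1$. It attains $g_0$ uniformly, by Lemma 4.1.

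Consider any solution that is smooth from a time $t_0>0$ onward and has $|u(t_0)|\le\kappa_1$. On a short interval after $t_0$ its $X$-norm is below $\kappa$, and the shifted data satisfy $D\le\varepsilon$. So it agrees there with the solution of Proposition 3.2 restarted at $t_0$. Consequently $g$ has a unique maximal smooth continuation with $N\le\kappa_1$, defined on some $(0,T^*)$ with $T^*\le T$. Proposition 5.1 improves the bound to $N\le CE\le\kappa_1/2$.

The boundary data are smooth on $[T^*/2,T]$. Hence there is $S_0>0$ such that, for every $t_0\in[T^*/2,T^*)$, the restarted solution exists until time $\min\{t_0+S_0,T\}$. By the local uniqueness just noted, it agrees with $g$ before $T^*$. So $g$ extends smoothly to $T^*$, and beyond it if $T^*<T$. Since $N(S)$ is continuous, $T^*=T$. The associated Ricci flow has the stated properties.

**Failure for $\alpha<1/2$.** Let $M=[0,1]\times\mathbb T^n$, let $g_0=h$ be the flat product metric, and let $\eta=0$. Fix a small $T$ and an exponent $\alpha'\in(\alpha,\frac12)$. Take a cutoff $0\le\zeta(t)\le1$ that vanishes near $0$ and equals $1$ for $t\ge T/2$. On both boundary components prescribe
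$$\gamma=e^{2b}dy_1^2+e^{-2b}dy_2^2+\sum_{i>2}dy_i^2,\qquad b(t)=\rho^{\alpha'}\zeta(t)\sin(t/\rho^2).$$
Then $\|k\|_\alpha=O(\rho^{\alpha'-\alpha})\to0$ as $\rho\to0$. If Theorem 2 held for $\alpha$, the flows would exist up to time $T$. Moreover, the distance $L(T)$ between the two boundary components would stay bounded as $\rho\to0$.

By uniqueness, we may take each flow to equal $h$ for small $t$. By forward uniqueness it is invariant under translations and reflections in each $y_i$. Thus $G=ds^2+\sum e^{2u_i}dy_i^2$. Write $'$ for the arclength derivative, and put $m=\sum u_i'$ and $Q=\sum(u_i')^2$. The Ricci flow gives
$$\partial_tu_i=u_i''+mu_i',\qquad \partial_t(ds)=(m'+Q)\,ds,\qquad \partial_tm=m''+mm'-Qm.$$
Since $m$ has zero initial and boundary values, $m\equiv0$. Hence $dL/dt=e(t):=\int Q\,ds$. The function $f=(u_1-u_2)/2$ solves $\partial_tf=f''$ with boundary values $b$, so $|f|\le\rho^{\alpha'}$.

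At fixed distance $s$ from the left end, the equation becomes $\partial_tf=f''-Vf'$, where $V=\int_0^sQ$. Take $\varphi\in C_c^\infty(0,1)$ of integral $1$, and put $\bar f(t)=\int f\,\rho^{-1}\varphi(s/\rho)\,ds$. Cauchy–Schwarz and one integration by parts in each term give
$$|b-\bar f|\le C(\rho e)^{1/2},\qquad |d\bar f/dt|\le C\rho^{-3/2}e^{1/2}+C\rho^{\alpha'-1}e.$$
Multiply by $\sin(t/\rho^2)$ and integrate by parts in time. With constants depending on $T$,
$$c\rho^{\alpha'}\le\int_0^Tb\sin(t/\rho^2)\,dt\le C\Big(\rho\int_0^Te\Big)^{1/2}+C\rho^{1+\alpha'}\int_0^Te+C\rho^{2+\alpha'}.$$
Since $\alpha'<\frac12$, this forces $L(T)-1=\int_0^Te\to\infty$ as $\rho\to0$, a contradiction. ∎

The example concerns Theorem 2 together with its estimate. We make no claim about $\alpha=1/2$, or about the optimal exponent in Theorem 3.

## 6. Proof of Theorem 3

Fix a small $\theta>0$. Call a quantity *controlled* if it is bounded in terms of $\Sigma,\sigma,\alpha,K,\theta$; for a radius this means bounded below. We construct an $r$-regular metric $h$ with $r$ controlled and $|g_0-h|\le C(n)\theta$.

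**The collar.** Write $g_0=ds^2+g_s$ for $s<1/K$, where $s=\operatorname{dist}(\cdot,\Sigma)$. Put $A_s=\frac12\partial_sg_s$ and $m=\operatorname{tr}A_s$. The traced Riccati equation gives
$$m'+|A_s|^2\le K,\qquad m(0)=-\mathcal H(g_0)\le K.$$
In particular $m'\le K-m^2/n$. As $m$ stays finite on $[0,1/K)$, it follows that $m\ge-C(n,K)$ on $[0,1/(2K)]$. Integrating, as in the argument of Brocks and Dai–Wei [DW], gives $\int_0^{1/(2K)}|A_s|^2ds\le C(n,K)$. By Cauchy–Schwarz,
$$e^{-C(n,K)\sqrt s}\,g_0^T\le g_s\le e^{C(n,K)\sqrt s}\,g_0^T.$$

Mollify $g_0^T$ to a metric $\bar\sigma$ that is $\theta/2$-close to it and has controlled derivatives of every order. For a controlled $s_0$, the product $h_0=ds^2+\bar\sigma$ is then $\theta$-close to $g_0$ on $\{s<4s_0\}$.

**Interior charts.** We use the local Anderson–Cheeger theorem [AC], [He, Theorem 1.2]. It says that lower bounds for the Ricci curvature and injectivity radius on a neighbourhood of fixed size give coordinates, on a ball of definite radius, in which the metric is $\theta$-close to $\delta$.

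So there is a controlled $\ell\le s_0/100$ with the following property. Each ball $B(p,100\ell)$ with $s(p)\ge2s_0$ has coordinates $x$, centred at $p$, such that $x^*\delta$ is $\theta$-close to $g_0$.

Choose a maximal $\ell$-separated set in $\{s\ge2s_0\}$. By counting volumes in these charts, it splits into $J\le C(n)$ classes such that the balls $B(p,10\ell)$ in each class are disjoint. Let $V_j$ be the union of $\{s<2s_0\}$ and the balls $B(p,\ell)$ from the first $j$ classes. Then $V_J=M$. Put $\ell_j=10^{-j}\ell$.

**Gluing.** We construct by induction a metric $h_j$ on the $\ell_j$-neighbourhood of $V_j$ such that:

* $h_j$ is $C(n)\theta$-close to $g_0$;
* $h_j=h_0$ on $\{s<2s_0\}$;
* the curvature of $h_j$ and all its covariant derivatives are controlled.

For a related smoothing result without boundary, see [Gw].

Suppose $h_j$ is given, and let $V(c)$ be the $c\ell_j$-neighbourhood of $V_j$. Closeness to $g_0$ bounds the volumes of small balls from below. Together with the curvature bound, this controls the injectivity radius of $h_j$ on $V(0.9)\cap\{s\ge s_0\}$, by [CGT].

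Mollifying functions of the distance to $V_j$, we obtain cutoffs $\chi$ and $\chi'$ with controlled $h_j$-derivatives. We take $\chi=1$ on $V(0.2)$ with support in $V(0.3)$, and $\chi'=1$ on $V(0.4)$ with support in $V(0.5)$.

Let $p$ be in class $j+1$, with coordinates $x$. Put $\rho=\rho_0\chi'$, where $\rho_0$ is a small controlled constant. On $B(p,2\ell)$ define
$$\tilde x(q)=\int_{T_qM}x\big(\exp^{h_j}_q(\rho(q)v)\big)\,\vartheta(v)\,dv,$$
where $\vartheta$ is a radial mollifier supported in the unit ball. Set $\tilde x=x$ where $\rho=0$. This map is smooth.

We claim that $\tilde x^*\delta$ is $C(n)\theta$-close to $g_0$. If $\rho(q)=0$, then $d\rho(q)=0$, and so $d\tilde x_q=dx_q$. Otherwise put $\Psi=x\circ\exp_q^{h_j}$. Differentiating under the integral and using the Jacobi equation gives
$$d\tilde x_q=\int d\Psi(\rho(q)v)\,\vartheta(v)\,dv+O(K'\rho_0),$$
where $K'$ is controlled and independent of $\rho_0$.

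For small $\rho_0$, the differential $d\Psi$ is within $C(n)\theta$ of $O(d)$ throughout the ball of radius $\rho(q)$. By continuity it stays near one component of $O(d)$. The rigidity estimate of Friesecke, James and Müller [FJM, Theorem 3.1] states that, on a ball,
$$\inf_{O\in SO(d)}\|d\Psi-O\|_{L^2}\le C(d)\,\|\operatorname{dist}(d\Psi,SO(d))\|_{L^2}.$$
Apply it after a reflection if necessary. It shows that the average above is within $C(n)\theta$ of a single orthogonal matrix. Taking $K'\rho_0\le\theta$ proves the claim.

Now set $h_{j+1}=h_j$ on $V(0.1)$, and
$$h_{j+1}=\chi h_j+(1-\chi)\,\tilde x^*\delta$$
on each ball $B(p,2\ell)$ of class $j+1$. These definitions agree on overlaps, and they cover the $\ell_{j+1}$-neighbourhood of $V_{j+1}$.

On $V(0.4)$ we have $\rho=\rho_0$. There $\tilde x$ is the integral of the bounded function $x$ against a kernel with controlled derivatives, so $h_{j+1}$ has controlled derivatives with respect to $h_j$. Off the support of $\chi$, the metric $h_{j+1}$ is flat. This completes the induction. The closeness constant still depends only on $n$, since there are at most $C(n)$ steps.

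**Conclusion.** The metric $h=h_J$ is $r$-regular with $r$ controlled. Indeed, we can use product charts near $\Sigma$, and normal coordinates elsewhere by [CGT].

Since $h^T=\bar\sigma$, the tensor $k$ is controlled in $C^\alpha(\Sigma\times[0,1])$ and satisfies $|k(0)|\le C(n)\theta$. Hence, for $T\le1$,
$$E\le C(n)\theta+K''T^{\alpha/2}$$
with $K''$ controlled. Choose $\theta=\theta(n,\alpha)$, and then $T$, so that $E\le\varepsilon_*$. Theorem 2 completes the proof. ∎
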